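\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title{Area of Julia sets of real quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quadratic Julia sets of positive area exist, but it is not known whether a real quadratic polynomial can have one. The question is open only for infinitely renormalizable parameters. We prove that the Julia set of $z^2+c$, $c\in\R$, has zero area whenever at most finitely many of its renormalizations are period doublings. The other renormalizations may have any periods, small or large, bounded or not. Together with a theorem of Dudko and Sutherland, this shows that the Julia set has Hausdorff dimension less than two for every real stationary combinatorics.
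\end{abstract}
\maketitle

\section{Introduction and main results}

The problem of deciding which polynomial Julia sets have positive area goes back to Fatou. Let $P_c(z)=z^2+c$. Lyubich \cite{Lyu91} and Shishikura \cite{Shi} proved that $J(P_c)$ has zero area unless $P_c$ has an irrationally indifferent cycle or is infinitely renormalizable. Buff and Ch\'eritat \cite{BC} found Julia sets of positive area of both kinds. Infinitely renormalizable examples of bounded type were later constructed by Avila and Lyubich \cite{AL22} for primitive combinatorics, and by D.~Dudko and Lyubich \cite{DL} for satellite combinatorics. Qiao and Qu \cite{QQ} obtained non-renormalizable cubic examples with a Cremer point, and in \cite{QQ26} they gave arithmetic conditions for positive area in degree two.

None of the quadratic examples is real. A real quadratic polynomial has no irrationally indifferent cycle, so only infinitely renormalizable parameters are in question. The following problem is stated in the appendix of \cite{AL22}.

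\begin{problem}
Can the Julia set of a real quadratic polynomial have positive area?
\end{problem}

Let $c$ be real and $P_c$ infinitely renormalizable. We write $I_0\supset I_1\supset\cdots$ for all its restrictive intervals around $0$, and $1=q_0<q_1<\cdots$ for their periods. The passage from $I_n$ to $I_{n+1}$ is a \emph{period doubling} if $q_{n+1}=2q_n$. Otherwise it is \emph{primitive}.

Zero area is known when the combinatorics is sufficiently complicated, in a sense that is not explicit, by work of Yarrington \cite{Ya} and of Avila and Lyubich \cite{AL08}. For periodic combinatorics there is also a trichotomy \cite{AL08}; see \cite[\S2.1]{DS} for this formulation.

\begin{theorema}[Avila and Lyubich]
Let $f$ be a periodic point of renormalization. There are neighborhoods $V^n$ of the critical point, of diameter comparable to that of the $n$th little Julia set, such that the area $\eta_n$ of the set of points whose orbits enter $V^n$ behaves in one of three ways: $\eta_n$ decays exponentially, $\eta_n\asymp1/n$, or $\inf\eta_n>0$. In the first case $\dim_HJ(f)<2$.
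\end{theorema}

Which case occurs is a quantitative question. For period doubling it was answered with computer assistance \cite{DS}.

\begin{theoremb}[A.~Dudko and Sutherland]
If every renormalization of $P_c$ is a period doubling, then $\dim_HJ(P_c)<2$.
\end{theoremb}

Their criterion was extended to other real periodic points of renormalization in \cite{Du}, and was adapted to the quartic Fibonacci map in \cite{Zh}. It requires a separate computation for each combinatorics. In this paper we treat all primitive real combinatorics at once. Our main result is the following.

\begin{theorem}\label{main}
Let $c\in\R$. If at most finitely many renormalizations of $P_c$ are period doublings, then $J(P_c)$ has zero area.
\end{theorem}

\begin{corollary}\label{cor}
Let $c\in\R$ and let $P_c$ be infinitely renormalizable. If its combinatorics is stationary, or is periodic and contains no period doubling, then $\dim_HJ(P_c)<2$.
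\end{corollary}

\begin{remark}
The examples of \cite{AL22} are primitive and stationary, so both statements are false for complex $c$. We do not solve the Problem completely. Theorem \ref{main} and Theorem B leave open the parameters with infinitely many period doublings and infinitely many primitive renormalizations.
\end{remark}

The proof has a real part and a complex part. In both, $P=P_c$ is real, infinitely renormalizable, and has no period doubling. The real part is an a priori bound with explicit constants. We write $\lambda I_n$ for the dilation of $I_n$ by the factor $\lambda$.

\begin{proposition}\label{real}
For every $n\ge1$, the iterate $P^{q_n-1}$ maps a neighborhood of $P(I_n)$ diffeomorphically onto the interior of $6I_n$. Every postcritical point in the interior of $2.1\,I_n$ lies in $I_n$.
\end{proposition}

Real bounds go back to Sullivan \cite{Su}; see \cite{LS,Sh} for related cross-ratio estimates. We obtain the constants by finding a quantity that does not deteriorate along the principal nest of \cite{Lyu97}.

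For the complex part, let $\mathcal B_n$ be the set of all inverse branches of the iterates $P^k$, $k\ge0$, that are holomorphic near $\inter I_n$. For $\psi\in\mathcal B_n$, let $d_n(\psi)$ be the distance between the images of the two endpoints of $I_n$. Put
\[\Sigma_n=\sum_{\psi\in\mathcal B_n}d_n(\psi)^2 .\]

\begin{theorem}\label{contr}
For every $n\ge0$ we have $\Sigma_{n+1}\le0.95\,\Sigma_n$.
\end{theorem}

To prove this, we surround $I_{n+1}$ by pullbacks of a single explicit annulus. A version of Yoccoz's lemma on children \cite{Mi} shows that their total modulus is at least that of the original annulus, whatever the combinatorics. Turning moduli into area is the method of McMullen \cite{BH}, Lyubich and Shishikura. Here the annuli around different copies of $I_{n+1}$ overlap, and the new point is to count only their non-returning parts. These parts are pairwise disjoint. A convexity property of holomorphic functions shows that they carry a definite share of the area, and it needs no distortion bound.

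All numerical estimates in the paper are evaluations of elementary functions. The final one is the five-row table in Section \ref{Scontr}.

\section{Pick functions and tame maps}

For an open interval $T$ put $\C_T=(\C\setminus\R)\cup T$. A \emph{Pick function on $T$} is a holomorphic function on $\C_T$ that is real on $T$ and preserves the upper half-plane. We write $\Psi[u,v]$ for the difference quotient, with $\Psi[u,u]=\Psi'(u)$. If $T=(-L,L)$, the Nevanlinna representation gives a positive measure $m$ on $[-1/L,1/L]$ such that
\begin{equation}\label{rep}
\Psi[u,v]=\int\frac{dm(s)}{(1-su)(1-sv)} .
\end{equation}
In particular, the derivative of a Pick function is convex.

\begin{lemma}\label{pick}
Let $\Psi$ be a Pick function on $(-L,L)$ and let $u,v,w\in(-L,L)$.
\begin{itemize}
\item[(a)] If $v<w$, then $\dfrac{L+v}{L+w}\le\dfrac{\Psi[u,w]}{\Psi[u,v]}\le\dfrac{L-v}{L-w}$.
\item[(b)] If $u<v<w$, then $\Psi'(v)\Psi[u,w]\le\Psi[u,v]\Psi[v,w]$. If $v<u<w$, the opposite inequality holds.
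\item[(c)] $\Psi'(u)\Psi'(v)\le\dfrac{(L^2-uv)^2}{(L^2-u^2)(L^2-v^2)}\,\Psi[u,v]^2$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), compare the integrands in \eqref{rep}. Let $E$ denote the mean with respect to $dm(s)/(1-sv)^2$, and let $h_u(s)=(1-sv)/(1-su)$. Then (b) is Chebyshev's inequality for the monotone functions $h_u$ and $h_w$. If $h_-$ and $h_+$ are the extreme values of $h_u$, then
\[E(h_u^2)\le(h_++h_-)Eh_u-h_+h_-\le\frac{(h_++h_-)^2}{4h_+h_-}(Eh_u)^2,\]
which is (c).
\end{proof}

For $0<\theta\le\pi/2$, let $D_\theta(T)$ be the lens around $T$ bounded by the two circular arcs that meet $T$ at its endpoints at angle $\theta$. Thus $D(T)=D_{\pi/2}(T)$ is the disk with diameter $T$. By the Schwarz lemma, a Pick function $\Psi$ on $T$ maps $D_\theta(T)$ into $D_\theta(\Psi(T))$, and $\Psi:T\to\Psi(T)$ does not expand the Poincar\'e metric \cite{Su}. On an interval $(u,v)$ this metric has density $\frac1{x-u}+\frac1{v-x}$.

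Until Section \ref{Smain}, $f$ is one of the maps $P^{q_n}|I_n$, $n\ge0$, after a linear change of coordinate. We choose the coordinate so that $f$ has a minimum at $0$ and its orientation reversing fixed point is $-1$. Then $I_n$ becomes $I=[-\beta,\beta]$, where $f(\beta)=\beta$. The next restrictive interval becomes $I'=[-\beta',\beta']$, of period $p\ge3$. We call $f^j(I')$, $0\le j<p$, the \emph{cycle intervals}. Three intervals with disjoint interiors have no common point, so the cycle intervals contain neither $-1$ nor its preimages. Since $p\ge3$, we have $f^2(0)>1$. All periodic points of $f$ are repelling.

The critical values of the iterates of $P$ are real. Hence there is a univalent Pick function $\Psi$ with
\[\Psi(f(z))=z^2 .\]
We call $f$ \emph{tame} if $\Psi$ is a Pick function on $(-6\beta,6\beta)$. For $n=0$ the function $\Psi$ is affine, so $f$ is tame. \emph{In Sections 2--5 we assume that $f$ is tame.}

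The inverse branches of $f$ are $\psi_\pm=\pm\sqrt\Psi$. Put $a=\psi_+(1)$, so that $-\beta<f(0)<-a$. Define $\gamma,b>0$ and $K_0$ by
\[\Psi(-a)=\gamma^2,\qquad\Psi(-\beta)=-b^2,\qquad K_0=\frac{\gamma^2+b^2}{1-\gamma^2}.\]
Note that $\Psi(-1)=1$, $\Psi(1)=a^2$ and $\Psi(\beta)=\beta^2$.

\begin{lemma}\label{geom}
The following bounds hold.
\begin{itemize}
\item[(a)] $1.845<\beta<2.5$, \ $\max\{1.58,\,0.76\beta\}<a<1.925$, \ and $a^2\le1+\dfrac{14\beta(\beta-1)}{6\beta+1}$.
\item[(b)] $\psi_+'\le0.412$ on $[1,\beta]$.
\item[(c)] $K_0\le\dfrac{(6\beta+1)^2(\beta-1)(a+1)}{70\beta^2(\beta+a)}\le0.581$. In particular $\gamma^2\le K_0/(1+K_0)<0.37$.
\end{itemize}
\end{lemma}

\begin{proof}
We use Lemma \ref{pick}(a) with $L=6\beta$.

(a) We have $\Psi[-1,\beta]=\beta-1$ and $\Psi[-1,-\beta]>1/(\beta-1)$. Hence $(\beta-1)^2>5/7$, and $\beta>1.845$. Now compare $\Psi[-1,1]=(a^2-1)/2$ with $\Psi[-1,\beta]$ and with $\Psi[-1,-a]<1/(a-1)$. This gives
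\[\frac{10\beta(\beta-1)}{6\beta-1}\le a^2-1\le\frac{14\beta(\beta-1)}{6\beta+1},\qquad(a^2-1)(a-1)<\frac{2(6\beta+a)}{6\beta-1}.\]
If $\beta\ge2.5$, the first inequality gives $a>1.917$, which contradicts the last. So $\beta<2.5$ and $a^2\ge1+\frac{25}{14}(\beta-1)$, which yields the lower bounds on $a$. If $\beta\ge2.2$, the last inequality gives $a<1.925$. If $\beta\le2.2$, the second gives $a<1.9$.

(b) Since $\psi_+'$ is convex, it suffices to check the endpoints. There
\[\psi_+'(1)\le\frac{a^2-1}{4a}\cdot\frac{6\beta+1}{6\beta-1},\qquad\psi_+'(\beta)\le\frac{(\beta-1)(6\beta+1)}{10\beta^2}\le0.384 .\]
The first bound is less than $0.412$ in each of the cases $\beta\ge2.2$ and $\beta\le2.2$.

(c) Put $R_1=\Psi[-\beta,-a]/\Psi[-a,-1]$ and $R_2=\Psi[1,\beta]/\Psi[-1,1]$. Then
\[K_0=R_1R_2\,\frac{(\beta-1)(a+1)}{2(\beta+a)} .\]
By \eqref{rep}, $R_1$ and $R_2$ are the means of $r_1=\frac{1+s}{1+\beta s}$ and $r_2=\frac{1+s}{1-\beta s}$ with respect to two probability measures. The density of the first measure with respect to the second is proportional to $\frac{1-s}{1+as}$, so it is at most $\frac75\cdot\frac{6\beta+1}{6\beta-1}$.

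Let $M=\frac{6\beta+1}{5\beta}$ be the maximum of $r_2$. The function $r_1$ is a convex decreasing function of $r_2$. Comparison with the chord gives $0\le r_1-\frac57M\le\frac{\beta-1}{\beta+1}(M-r_2)$. Since $\beta<2.5$, we get
\[R_1-\tfrac57M\le\tfrac75\cdot\tfrac{6\beta+1}{6\beta-1}\cdot\tfrac{\beta-1}{\beta+1}(M-R_2)\le\tfrac57(M-R_2).\]
Thus $R_1R_2\le\frac57M^2$, which is the first inequality in (c). The bound increases with $a$ and with $\beta$, and at $(a,\beta)=(1.925,2.5)$ it is less than $0.581$.
\end{proof}

\section{Puzzle pieces and their children}\label{Spuzzle}

Let $D=D(\inter I)$. Since $b<\beta$, we have $\Psi(D)\subset\{|w|<\beta^2\}$. So $f$ extends to a proper map of degree two from the subdomain $\{z:z^2\in\Psi(D)\}$ of $D$ onto $D$. Preimages will always refer to this map.

Let $V$ be the unit disk. For $j\ge1$ put $T_j=\psi_+^j((-1,1))$ and $V_j=\psi_+^j(V)\subset D(T_j)$. The intervals $T_1=(1,a),T_2,\dots$ are consecutive and converge to $\beta$. Put
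\[C=\{z:z^2\in D((-b^2,\gamma^2))\},\qquad W=f^{-1}(-V_1),\qquad\cA=V\setminus\overline C .\]
The set $W$ lies in $\{z:z^2\in D((\gamma^2,1))\}\subset\cA$. It has two components, and $f^2$ maps each of them conformally onto $V$. Moreover
\[f^{-1}(V)=\pm V_1,\qquad f^{-1}(V_j)=\pm V_{j+1},\qquad f^{-1}(-V_j)\subset C\quad(j\ge2).\]

A \emph{piece of time $n$} is a component of $f^{-n}(V)$. By the last display, a piece of positive time that meets $V$ lies in $W$ or in $C$. It follows that two pieces are either disjoint or nested, and that the one of larger time is the inner one. A cycle interval that meets a piece is contained in it.

Let $S$ be the set of points of $V$ whose orbits meet $C$. It consists of $C$ and the images of $C$ under all compositions of the two inverse branches of $f^2:W\to V$. Every point whose orbit meets $C$ lies in
\[\cL=S\cup\bigcup_{j\ge1}\pm\psi_+^j(S).\]

Let $U\ni0$ be a piece of time $n$, and let $\deg U$ be the degree of $f^n:U\to V$. We call $U$ \emph{good} if all critical values of this map lie in $C$. For instance, $V$ is good. For a good piece put
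\[U^*=U\cap f^{-n}(C),\qquad\cA_U=U\cap f^{-n}(\cA),\qquad E_U=U\cap f^{-n}(V\setminus S).\]
Then $U^*$ is a disk containing $I'$, and $\cA_U$ is an annulus that covers $\cA$ with degree $\deg U$. A piece of larger time that meets $U$ lies in $U^*$ or in $\cA_U$. In particular, the annuli of different good pieces are disjoint, and they all surround $I'$.

We call a good piece \emph{clean} if $\cA_U$ contains no point of the critical orbit. We call it \emph{terminal} if it meets no cycle interval other than $I'$.

\begin{lemma}\label{kraft}
The sum of $1/\deg U$ over all terminal pieces $U\ne V$ is at least $1$.
\end{lemma}

\begin{proof}
A \emph{child} of a good piece $U$ is a piece $U'\ni0$ that some iterate $f^k$ maps onto $U$ with degree two. It is good exactly when $f^k(0)\in U^*$. A child determines its parent, and the first return of $0$ to $U$ gives a child. Children of clean pieces are good and clean.

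Let $x$ be a point of the critical orbit, and follow it until it first enters $U^*$. The pullback of $U$ along this orbit is univalent, because any piece of larger time that contains $0$ lies in $U^*$. Applying this to $x=f^k(0)$, we see that every child of $U$ contains a good child of $U$ whose time is at least as large.

\emph{Claim 1. If $U$ has only one good child $U'$, then $U'$ is clean.} Suppose that $x=f^j(0)\in\cA_{U'}$. Then $f^k(x)$ lies in a piece $Q\subset\cA_U$ that is a univalent pullback of $U$. As $f^k(0)\notin Q$, the piece $Q$ lifts univalently to a piece containing $x$. Pull this piece back along the critical orbit until it first contains $0$. We obtain a child of $U$ of larger time than $U'$, and hence a second good child.

\emph{Claim 2. A clean piece $U$ with only one child is terminal.} The child is the first return domain $U'\ni0$, with some return time $q\le p$. A point of the critical orbit in $U\setminus U'$ would lie in a univalent return domain, and pulling that domain back would give a second child. So the orbit of $0$ under $f^q$ stays in $U'$. The real traces of the successive pullbacks of $U$ then shrink to a restrictive interval of period $q$. Hence $q=p$, and $U$ is terminal.

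The first return times of $0$ to the nested pieces around $0$ are eventually constant. As in Claim 2, this constant is $p$. So all good pieces of large time are terminal.

Let $w(U)$ be the sum of $\deg U/\deg U'$ over all terminal pieces $U'$ obtained from $U$ by passing to good children zero or more times. If $U$ is terminal, then $w(U)\ge1+\frac12+\frac14+\dots=2$. Otherwise $w(U)$ is half the sum of $w$ over the good children of $U$. By downward induction on time, Claim 2 gives $w(U)\ge2$ for clean $U$. A second downward induction, using Claim 1, gives $w(U)\ge1$ for all good $U$. This proves the lemma if $V$ is not terminal. If $V$ is terminal, we use $w(V)-1\ge1$.
\end{proof}

Let $\mathcal X$ be the set of inverse branches of the iterates of $f$ that are holomorphic near $\inter I'$. The postcritical points in a terminal piece $U$ all lie in $\inter I'$. So every $\chi\in\mathcal X$ extends univalently to $U$.

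\begin{lemma}\label{disj}
The sets $\chi(E_U)$, where $\chi\in\mathcal X$ and $U\neq V$ is terminal, are pairwise disjoint subsets of $\cL$.
\end{lemma}

\begin{proof}
They lie in $\cL$ because $U\subset C$. Suppose that $z\in\chi(E_U)\cap\chi'(E_{U'})$. Let $n\le n'$ be the times of the pieces $\chi(U)$ and $\chi'(U')$.

If $n=n'$, the two pieces coincide. Then $U$ and $U'$ are both the first image of this piece that contains $0$, so $(\chi,U)=(\chi',U')$.

If $n<n'$, then $f^n(\chi'(U'))$ is a piece of positive time that contains the point $f^n(z)\in V\setminus S$. So this piece lies in $W$ and is mapped univalently onto $V$. Since $f^n:\chi(U)\to V$ is unramified over $\cA\supset W$, the map $f^{n'}$ is univalent on $\chi'(U')$. This contradicts $\deg U'\ge2$.
\end{proof}

\section{The proof of Proposition \ref{real}}

By induction on $n$, it suffices to prove the following two statements for a tame map $f$. The first of them says that the renormalization of $f$ is tame.
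\begin{itemize}
\item[(R1)] For some $Y\ge6\beta'$, the map $f^{p-1}$ sends a neighborhood of $f(I')$ diffeomorphically onto $(-Y,Y)$.
\item[(R2)] The cycle intervals other than $I'$ are disjoint from $(-2.1\beta',2.1\beta')$.
\end{itemize}

Our basic tool is the Schwarz lemma in the coordinate $x^2$. Suppose that an iterate $F$ of $f$ maps a subinterval of $\pm(0,r)$ diffeomorphically onto $(-y,y)$. Up to sign, the square of $F^{-1}$ is a Pick function. Hence
\begin{equation}\label{schw}
|F'(x)|\ge\frac y{|x|}\cdot\frac{1-F(x)^2/y^2}{1-x^2/r^2}.
\end{equation}
We also use the inequality
\begin{equation}\label{gain}
\frac1{\tau(1-\tau^2)}\ge2.598\qquad(0<\tau<1).
\end{equation}

\subsection{A reduction}
For $x\in I'$ put $A_p(x)=|(f^p)'(x)|/(2|x|)$.

\begin{lemma}\label{red}
Suppose that $f^{p-1}$ maps a neighborhood of $f(I')$ diffeomorphically onto $(-Y,Y)$. If
\begin{equation}\label{F1}
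A_pY\ge\max\{5,\ 12.5(1-\beta'^2/Y^2)\}\quad\text{on }I',
\end{equation}
then {\rm(R1)} holds. If moreover
\begin{equation}\label{F2}
A_p(x)|f^j(x)|\ge5\qquad(x\in I',\ 0<j<p),
\end{equation}
then {\rm(R2)} holds.
\end{lemma}

\begin{proof}
In the variable $w=f^p(x)$ we have $\beta'^2=\int dw/A_p$, where the integral is over $f^p(I')\subset I'$. So $Y/\beta'\ge\frac12\min A_pY$. Applying \eqref{F1} three times gives $Y/\beta'\ge2.5$, then $Y/\beta'\ge5.25$, then $Y/\beta'\ge6$.

Let $d=\min_{I'}|f^j|$. The function $w\mapsto f^j(x)^2$ extends to $(-Y,Y)$, where it is positive and, up to sign, a Pick function. So its logarithmic derivative is at most $2Y/(Y^2-w^2)$ in absolute value. We may take $Y=6\beta'$. Then
\[5\beta'^2\le\int|f^j(x)|\,dw\le d\sqrt{\tfrac75}\int_{-\beta'}^{\beta'}\sqrt{\frac{Y+w}{Y-w}}\,dw=12\sqrt{\tfrac75}\arcsin\big(\tfrac16\big)\,d\beta'<2.378\,d\beta' .\]
Thus $d>2.1\beta'$.
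\end{proof}

\subsection{One step of the principal nest}
Let $I^0=(-1,1)$. Let $I^{k+1}$ be the domain containing $0$ of the first return map to $I^k$, and let $t_k$ be its return time. The other branches of this return map are called \emph{lateral}. We have $t_k\le p$, with equality for large $k$. A level $k\ge1$ is \emph{regular} if $f^{t_{k-1}}(0)\notin I^k$. Level $0$ is regular by convention.

Fix a regular level $k$. Write
\[I^k=(-r,r),\quad I^{k-1}=(-\hat r,\hat r),\quad J=I^{k+1},\quad t=t_k,\quad g=f^t|J,\quad A(x)=\frac{|g'(x)|}{2|x|},\]
with $\hat r=1$ if $k=0$. A time $0<j<t$ is \emph{inward} if $|f^j(x)|$ is a decreasing function of $|x|$ on $J$. Let $y$ be the minimum of $\hat r$ and of the numbers $|f^j(0)|$ over all inward times $j$. Then $r\le y\le\hat r$. The condition that we shall propagate is
\begin{equation}\tag{H}
A(x)\,y\ge\max\{5,\ 7.5(1-g(x)^2/y^2)\}\qquad(x\in J).
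\end{equation}

\begin{lemma}\label{ext}
Every lateral branch $f^n$ extends to a diffeomorphism from an interval $M\subset I^k\setminus\{0\}$ onto $(-y,y)$. If $k=0$ or $n\ge t$, then $M\cap J=\emptyset$.
\end{lemma}

\begin{proof}
There is nothing to prove for $k=0$. Let $k\ge1$, and let $x$ be a point of the lateral domain. Let $M\ni x$ be the maximal interval that $f^n$ maps diffeomorphically into $(-y,y)$. The points $f^j(\partial I^k)$, $j\ge1$, and $f^j(\partial J)$, $j>t$, lie outside $I^{k-1}$. In particular $M\subset I^k$.

Suppose that $f^j$ is monotone on an interval that joins a point of $J$ to a point $x'\notin J$ with $f^j(x')\in I^k$, and that $f^j$ maps this interval into $(-y,y)$. The interval contains a point of $\partial J$, so $j\le t$. The case $j=t$ is also impossible, since $f^t(\partial J)\subset\partial I^k$ would lie between two points of $I^k$. So $j<t$. This proves the last assertion.

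If $f^n(M)\ne(-y,y)$, then some $f^i$ with $0\le i<n$ maps an endpoint of $M$ to $0$, and $|f^j(0)|<y$ for $j=n-i$. The previous paragraph, applied to $x'=f^i(x)$, gives $j<t$. Hence $f^j(J)$ lies outside $I^k$, and the image under $f^j$ moves monotonically towards $I^k$ as we move away from $0$. So $j$ is inward, which contradicts the definition of $y$.
\end{proof}

Suppose that $t<p$. Let $N\ge1$ be the least integer with $g^N(0)\notin J$. The next regular level is $k+N$, and we denote its objects by $J_*,t_*,g_*,A_*,y_*$. Write $I^{k+N-1}=(-\rho,\rho)$, so that $y_*\le\rho\le r$.

For $0\le i<N$, the map $g^i$ sends $I^{k+i}\setminus I^{k+i+1}$ into $I^k\setminus J$. We call its composition with a lateral branch a \emph{passage}. A passage is a diffeomorphism from a subinterval of $I^k\setminus\{0\}$ onto $I^k$.

Let $x\in J_*$. The point $x_0=g(x)$ lies in $I^{k+N-1}\setminus I^{k+N}$. Successive passages take it to $x_1,\dots,x_s$, where $x_s=g_*(x)$ is the first of these points in $I^{k+N}$. We record three facts.
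\begin{itemize}
\item $|x_s|<|x_0|$.
\item The points $f^j(x)$, $0<j<t_*$, that lie in $(-\rho,\rho)$ are among $x_0,\dots,x_{s-1}$.
\item $f^{t_*-1}$ maps a neighborhood of $f(J_*)$ diffeomorphically onto $(-r,r)$.
\end{itemize}

Let $G=F\circ g^{N-1}$ be the first passage. If $N\ge2$, we call the step \emph{high} when $0\in g(J)$ and \emph{low} otherwise. We call it \emph{exceptional} if it is low, $k\ge1$, and the time of $F$ is less than $t$.

\begin{lemma}\label{first}
We have
\begin{equation}\label{G}
|G'(x_0)|\ge\sigma\,\frac y{|x_0|}\cdot\frac{1-x_1^2/y^2}{1-x_0^2/\rho^2},
\end{equation}
where $\sigma=1$ if the step is not exceptional. If the step is exceptional and {\rm(H)} holds, we can take $\sigma\ge\max\{0.68,\ 0.98\rho/r\}$, and moreover $|x_s|\le0.643r$ and $x_0^2\le y^2/5$.
\end{lemma}

\begin{proof}
Replacing $g$ by $-g$ if necessary, we assume that $g$ has a minimum at $0$. Let $M$ be the extended domain of $F$ given by Lemma \ref{ext}. In a high step, $g(0)<0$ and $M\subset(0,r)$. In a low step that is not exceptional, $M\cap J=\emptyset$. In both cases $M$ pulls back diffeomorphically under $g^{N-1}$ into $\pm(0,\rho)$. The same is trivially true for $N=1$. So \eqref{G} follows from \eqref{schw}.

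Now let the step be exceptional. Put $v=g(0)>0$, $X'=g^{N-1}(0)$ and $X=g^N(0)$. We first show that
\begin{equation}\label{ratio}
X'\le0.643X .
\end{equation}
Since level $k$ is regular, $f^{t-1}$ maps a neighborhood of $f(0)$ diffeomorphically onto $I^{k-1}$, and the earlier images of this neighborhood avoid $I^k$. So there is a Pick function $\Phi$ on $(-y,y)$ with $\Phi(g(x))=x^2$, and a point $x$ with $x^2<\Phi(y-)$ does not return to $I^k$ before time $t$. The point $X$ does return earlier, so $\Phi(y-)\le X^2$.

Put $u=X/y$. We bound $\Phi(X)=X'^2$ in three ways. Lemma \ref{pick}(a) gives $\Phi(X)\le\frac{2u}{1+u}\Phi(y-)$. Lemma \ref{pick}(b) and (H) give
\[\frac1{\Phi(X)}-\frac1{\Phi(y-)}\ge\frac{A(0)(y-X)}{(X-v)(y-v)}\ge\frac{7.5u(1-u)}{X^2}.\]
Finally, (H) gives $\Phi'\le y/5$ on $(v,r)$. Hence $\Phi(X)\le Xy/5$, and also $x_0^2\le\Phi(r-)\le y^2/5$. Therefore
\[\frac{X'^2}{X^2}\le\min\Big\{\frac{2u}{1+u},\ \frac1{1+7.5u(1-u)},\ \frac1{5u}\Big\}<0.413 .\]
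Here we use the three bounds for $u\le0.26$, for $0.26\le u\le0.5$ and for $u\ge0.5$ respectively. This proves \eqref{ratio}. In particular $|x_s|\le v\le X'\le0.643r$.

The map $g^{N-1}$ sends $(0,\rho)$ diffeomorphically onto $(X',r)$. Apply the Schwarz lemma to it in the coordinate $x^2$, and apply \eqref{schw} to $F$ at the point $Z=g^{N-1}(x_0)\ge X$. We obtain \eqref{G} with
\[\sigma=\frac{2(1-\xi)R^2}{(R+1)(R-\xi)},\qquad\xi=\frac{X'}Z\le0.643,\qquad R=\frac rZ\ge1 .\]
This expression decreases in $\xi$, so we may put $\xi=0.643$. Its minimum over $R$ is then $8\xi(1-\xi)/(1+\xi)^2>0.68$. Also $\sigma R>0.98$ for all $R\ge1$, and $R\le r/\rho$.
\end{proof}

To each later passage we apply \eqref{schw} with $y$ replaced by $r$. The product telescopes, and we obtain
\begin{equation}\label{step}
A_*(x)|x_0|\ge\Theta,\qquad A_*(x)|x_i|\ge\frac{r\,\Theta}{|x_0|}\quad(0<i<s),\qquad\text{where }\ \Theta=\sigma A(x)y\,\frac{1-x_s^2/r^2}{1-x_0^2/\rho^2}.
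\end{equation}
An inward time $j$ satisfies $|f^j(0)|\ge|f^j(x)|$. Hence $y_*\ge\min_{i<s}|x_i|$, and so $A_*y_*\ge\Theta$. In a low step the time $t$ is not inward, so $y_*\ge\min\{\rho,|x_1|,\dots,|x_{s-1}|\}$. By \eqref{gain} we get
\begin{equation}\label{low}
A_*(x)y_*\ge\frac{\rho\,\Theta}{|x_0|}\ge2.598\,\sigma A(x)y\,(1-x_s^2/r^2)\qquad\text{in a low step.}
\end{equation}

\begin{lemma}\label{prop}
Suppose that {\rm(H)} holds at a regular level with $t<p$. Then it holds at the next regular level. If $t_*=p$, then {\rm(R1)} and {\rm(R2)} hold.
\end{lemma}

\begin{proof}
Suppose first that the step is not exceptional. Since $|x_s|<|x_0|$ and $\rho\le r\le y$, condition (H) gives $\Theta\ge\max\{5,\,7.5(1-x_s^2/r^2)\}$. This implies (H) at the next level, and it implies \eqref{F2} if $t_*=p$. By \eqref{gain}, $A_*r\ge5\cdot2.598(1-x_s^2/r^2)$. So \eqref{F1} holds with $Y=r$.

Suppose now that the step is exceptional. Then \eqref{low} gives $A_*y_*\ge8.8(1-x_s^2/r^2)\ge5$, which implies (H). As $x_0^2\le y^2/5$, we have $A(x)y\ge6$. Hence
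\[A_*r\ge0.98\cdot2.598\cdot6\,(1-x_s^2/r^2)\ge15.2(1-x_s^2/r^2).\]
If $t_*=p$, then \eqref{F1} holds with $Y=r$. Two more rounds of the argument in Lemma \ref{red} give $r\ge7.4\beta'$. So $\Theta\ge0.68\cdot7.5(1-7.4^{-2})>5$ on $I'$, and \eqref{F2} holds.
\end{proof}

\subsection{The first step}
It remains to start the induction.

\begin{lemma}\label{top}
Let $|f(0)|\ge z>u>1>|v|$, where $u=f(z)$ and $v=f(u)$. Put
\[B=\frac{4zu}{\Psi'(-z)\Psi'(u)\Psi'(v)},\qquad\mu=-\frac vz,\qquad\tau=\frac{|v|}u .\]
Then
\begin{equation}\label{B}
Bz\ge12.26(1-\mu)(1+\mu/6).
\end{equation}
If $v\ge0$, then $B\ge5.3$ and $Bu\ge8.7$. If $v\le0$, then
\[B\ge5.3-2.2|v|\qquad\text{and}\qquad\frac{Bu}{1-\tau^2}\ge\max\{7.5,\ 12.5\tau\}.\]
\end{lemma}

\begin{proof}
Put $\nu=u/z$ and $e(\nu)=\frac{(36+\nu)^2}{35(36-\nu^2)}<1.118$. We use Lemma \ref{pick} with $L=6z$. Parts (b) and (c) give
\[B\ge\frac{4zu}{e(\nu)\,\Psi[-z,u]\,\Psi[-z,v]\,\Psi[v,u]}.\]
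Since $\Psi(-z)\ge0$, we have $\Psi[-z,u]\le z/(1+\nu)$ and $\Psi[-z,v]\le z\nu^2/(1-\mu)$. Part (a) gives $\Psi[v,u]\le7\Psi[-z,u]/(6+\mu)$. As $(1+\nu)^2\ge4\nu$, we obtain \eqref{B}.

By Lemma \ref{geom}, $1.58<a<z<\psi_+(a)<2.31$. So \eqref{B} gives $B\ge5.3$ for $v\ge0$. The lower bound for $B$ in \eqref{B} is concave in $v$ and exceeds $3.1$ at $v=-1$. This gives $B\ge5.3-2.2|v|$ for $v\le0$.

Let $v\le0$. By part (a),
\[\nu^2=\frac{\Psi(v)}{\Psi(u)}\ge\frac{1-\mu}{1+\nu}\cdot\frac{6-\nu}{6+\mu}.\]
If $\nu^2<0.512(1-\mu)$, then $\nu<0.716(1-\mu/2)$. In that case $(1+\nu)(6+\mu)\le10.296$, and the right side exceeds $0.513(1-\mu)$. This contradiction shows that $\nu^2\ge0.512(1-\mu)$. For $v\ge0$ we have $\Psi(v)\ge\Psi(0)$, and the same argument gives $\nu^2\ge0.512$. Then $Bu\ge8.7$ by \eqref{B}.

Finally let $v\le0$ again, so that $\mu=\tau\nu$. The exact value $\Psi[v,u]=z(1-\nu^2)/(\nu+\mu)$ gives
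\[\frac{Bu}{1-\tau^2}\ge T=\frac{4\nu(1-\tau\nu)}{e(\nu)(1-\nu)(1-\tau)} .\]
As $T$ increases with $\nu$, we may assume that $\nu^2=0.512(1-\tau\nu)$. Then $e(\nu)<1.086$. The inequality $4(1-\nu)\nu(1-\tau)\le(1-\tau\nu)^2$ gives $T\ge16\cdot0.512/1.086>7.5$. If $\tau\le3/4$, then $\nu\ge0.548$. If $\tau\ge3/4$, then $\nu\ge1/2$. In these two cases
\[\frac T\tau\ge\frac{4.53(1-0.548\tau)}{\tau(1-\tau)}\ge12.5\qquad\text{and}\qquad\frac T\tau\ge\frac{3.75(1-\tau/2)}{\tau(1-\tau)}\ge12.5\]
respectively.
\end{proof}

\begin{proof}[Proof of Proposition \ref{real}]
Consider level $0$, where $r=y=1$, $t\ge3$ and $J\subset(-\gamma,\gamma)\subset(-0.61,0.61)$. For $x\in J$ we apply Lemma \ref{top} with $z=|f^{t-2}(x)|$, $u=f^{t-1}(x)$ and $v=g(x)$. If $t=3$, then $A=B$.

If $t\ge4$, then $A/B$ is the product of $\Psi'(-z)/\Psi'(f(x))$ and of $t-3$ values of $1/\psi_+'$ on $(1,\beta)$. By \eqref{rep}, the first factor is at least $(5\beta/(6\beta-a))^2>1/1.1$. So $A\ge2.2B\ge2.2(5.3-2.2|v|)$, and (H) holds at level $0$.

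\smallskip\noindent\emph{Case 1: $t=p$.} The inverse branch $\psi_-\circ\psi_+^{p-2}$ is defined on $(f(0),\beta)$. So we take $Y=|f(0)|>1.58$. If $p\ge4$, then $AY>13$ on $I'$, and (R1) follows from Lemma \ref{red}.

Let $p=3$. On $I'$ we have $|v|/z<0.39$. In this range the lower bound for $B$ in \eqref{B} decreases in $z$, so we may replace $z$ by $Y$. Put $h=\beta'/Y<0.39$. Then
\[h^2=\frac1{Y^2}\int\frac{dv}A\le\frac1{12.26}\int_{-h}^h\frac{d\mu}{(1-\mu)(1+\mu/6)}\le\frac{2\artanh h}{12.26}.\]
This gives $h<0.173$, and then $h<1/6$. So (R1) holds.

In both cases (R2) holds, because the other cycle intervals avoid $(-1,1)$ and $2.1\beta'\le2.1\beta/6<1$.

\smallskip
If $4\le t<p$, Lemma \ref{prop} completes the proof. So let $t=3<p$. The step from level $0$ is not exceptional. By Lemmas \ref{red} and \ref{prop}, it suffices to prove (H) at the next regular level, together with \eqref{F1} and \eqref{F2} when $t_*=p$. Note that $J=(-\gamma,\gamma)$, and that $g$ decreases from $g(0)$ to $-1$ on $[0,\gamma)$. Since $A\ge3.1$, we have
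\begin{equation}\label{gam}
\gamma^2\le1/3.1\qquad\text{if }g(0)<0 .
\end{equation}

\smallskip\noindent\emph{Case 2: the step is low.} Here $g(0)<0$ and $\rho\le\gamma$. By \eqref{low}, both $A_*y_*$ and $A_*\rho$ are at least $8.05(1-x_s^2)$. With \eqref{gam}, this gives (H) at the next level. It also gives $A_*\ge14(1-x_s^2)$. So if $t_*=p$, then \eqref{F1} holds with $Y=1$, and $\beta'\le1/6$. In that case
\[\Theta\ge\frac{35}{36}\cdot\frac{5.3-2.2|x_0|}{1-3.1x_0^2}\ge5\]
on $I'$, and \eqref{F2} follows.

\smallskip
In the two remaining cases we extend the lateral branches further. These branches are $f^2$ on $\pm(\gamma,1)$. We claim that for $u=f^2(x)$ each of them extends to a diffeomorphism from a subinterval of $\pm(0,u)$ onto $(-u,u)$. Indeed, the inverse $\pm\psi_-^2$ is defined on $(f(0),f^2(0))\supset(-u,u)$. If $\psi_-^2(-u)<-u$, then $f^2$ would map $[-u,-1]$ monotonically into itself and would have a non-repelling fixed point.

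\smallskip\noindent\emph{Case 3: $N=1$.} We apply \eqref{schw} with $y=r=u$ to all the passages. This gives
\[A_*(x)|x_i|\ge\frac{Bu}{1-\tau^2}\,(1-x_s^2/u^2)\qquad(0\le i<s).\]
We have $x_s^2/u^2\le1/3$. For $x_0<0$ this follows from \eqref{gam}, and for $x_0>0$ from $u^2\ge0.512z^2>1.27$. So Lemma \ref{top} gives (H) at the next level, and \eqref{F2}. Together with \eqref{gain}, it also gives $A_*u\ge12.5(1-x_s^2/u^2)$.

Put $Y=f^2(0)\ge u$. By the claim for $x=0$, the map $f^{t_*-1}$ sends a neighborhood of $f(J_*)$ diffeomorphically onto $(-Y,Y)$. The function $w^{-1}(1-x_s^2/w^2)$ decreases for $w\ge u$. So we may replace $u$ by $Y$ in the last estimate, and \eqref{F1} follows.

\smallskip\noindent\emph{Case 4: the step is high.} Here $g(0)$ and $x_0$ are positive, and $g^i(x_0)<0$ for $0<i<N$. The inverse branches $\psi_\pm\circ\psi_-\circ\psi_+$ of $g$ map $(-u,0)$ into $\pm(0,1)$. So $G$ extends to a diffeomorphism from a subinterval of $(0,1)$ onto $(-u,u)$. As in \eqref{step}, we get
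\[A_*(x)|x_i|\ge Bu\,\frac{1-x_s^2}{1-x_0^2}\ge8.7\qquad(0\le i<s).\]
In particular $A_*\ge8.7/0.61>14$. This gives (H) at the next level, and it gives \eqref{F1} and \eqref{F2} with $Y=1$.
\end{proof}

\section{The proof of Theorem \ref{contr}}\label{Scontr}

We return to the notation of Section \ref{Spuzzle}. Fix a number $K$ with $K_0\le K\le0.581$, and put
\[\theta=2\arctan\sqrt K,\qquad\kappa=\frac{2\theta}{\pi-2\theta},\qquad\ell=\frac12\Big(\frac\theta{\sin^2\theta}-\cot\theta\Big),\qquad\lambda=\operatorname{arcosh}\frac1K .\]
The lens $D_\theta(T)$ has area $\ell|T|^2$. We have $C\subset\{|z|<\sqrt K\}\subset D_\theta((-1,1))$. By the Schwarz lemma,
\begin{equation}\label{S}
S\subset D_\theta((-1,1)),\qquad S\subset C\cup\{z:z^2\in D_\theta((\gamma^2,1))\},\qquad\psi_+^j(S)\subset D_\theta(T_j).
\end{equation}

\begin{lemma}\label{lower}
Let $F$ be univalent on the terminal pieces, and put $d=|F(\beta')-F(-\beta')|$. Then
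\[\sum_{U\ne V\ \mathrm{terminal}}\area F(E_U)\ge\Gamma d^2,\qquad\text{where }\ \Gamma=\frac{\frac{\pi^2}4e^\lambda-4+4\log\frac{16}{\pi^2}}{4\pi\big(1+\frac\kappa{2\lambda}\log\frac{1+K}{2K}\big)} .\]
\end{lemma}

\begin{proof}
Only bounded $F$ will occur, and we assume that $F$ is bounded. We first note that every square integrable holomorphic function $h$ on $V$ satisfies
\begin{equation}\label{berg}
\int_{V\setminus S}|h|^2\ge\frac1{1+\kappa}\int_V|h|^2 .
\end{equation}
To see this, transport the form $h\,dz$ to the strip $|\operatorname{Im}w|<\pi/2$ by $w=\log\frac{1+z}{1-z}$. The lens $D_\theta((-1,1))$ becomes the strip $|\operatorname{Im}w|<\theta$. By the Paley--Wiener theorem, the sum of the integrals of the squared modulus over the two lines $\operatorname{Im}w=\pm\phi$ increases with $\phi\ge0$. So the lens carries at most the fraction $2\theta/\pi$ of the total integral, and \eqref{berg} follows from \eqref{S}.

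Next we describe $\cA$. A real automorphism of the unit disk sends $D((-b^2,\gamma^2))$ to a disk $\{|w|<e^{-\lambda_1}\}$, and it sends $D((\gamma^2,1))$ to $D((e^{-\lambda_1},1))$. Since
\[\coth^2\frac{\lambda_1}2=\frac{(1+b^2)(1+\gamma^2)}{(1-b^2)(1-\gamma^2)}\le\frac{1+K_0}{1-K_0},\]
we have $\lambda_1\ge\lambda$. The modulus of $\cA$ is $\lambda_1/4\pi$.

Let $\omega$ be the fraction of a circle $|w|=\mathrm{const}$ that lies in $D((e^{-\lambda_1},1))$. As a function of $\log|w|\in(-\lambda_1,0)$, it is symmetric about the midpoint and decreases away from it. Integrating $|w|^{-2}$ over this disk, we find that the mean of $\omega$ is $\bar\omega=\lambda_1^{-1}\log\cosh(\lambda_1/2)$.

Let $U\ne V$ be terminal. We view $\cA_U$ as a flat cylinder of circumference $1$ and height $m_U=\lambda_1/(4\pi\deg U)$. Define a weight on $\cA_U$ that equals $1/(1+\kappa)$ on the lifts of $W$ and $1$ elsewhere. Each component of the lift of $W$ is mapped conformally onto $V$, and its intersection with $E_U$ corresponds to $V\setminus S$. The rest of $\cA_U$ lies in $E_U$. By \eqref{berg}, $\area F(E_U)$ is therefore at least the weighted area of $F(\cA_U)$. The Cauchy--Schwarz inequality on each horizontal circle now gives
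\[\area F(E_U)\ge\int_0^{m_U}\frac{l(s)^2}{1+\kappa\omega(s)}\,ds,\]
where $l(s)$ is the length of the image of the circle at height $s$.

Let $\mu_U$ be the sum of the $m_{U'}$ over the terminal pieces $U'\subsetneq U$. The image of the circle at height $s$ surrounds $F(I')$, so $l(s)\ge2d$. By the Gr\"otzsch inequality, its logarithmic capacity is at least $e^{2\pi(\mu_U+s)}d/4$. The length of a Jordan curve is at least $2\pi$ times its capacity. Hence
\[l(s)^2\ge d^2H(\mu_U+s),\qquad\text{where }\ H(\mu)=\max\{4,\ \tfrac{\pi^2}4e^{4\pi\mu}\}.\]
The function $H$ is convex, so $H(\mu_U+s)+H(\mu_U+m_U-s)$ increases away from the midpoint $s=m_U/2$. So does the symmetric function $1/(1+\kappa\omega(s))$. The inequalities of Chebyshev and Jensen give
\[\area F(E_U)\ge\frac{d^2}{1+\kappa\bar\omega}\int_{\mu_U}^{\mu_U+m_U}H .\]
By Lemma \ref{kraft}, the sum over $U$ is at least $d^2(1+\kappa\bar\omega)^{-1}\int_0^{\lambda_1/4\pi}H$. This quantity increases with $\lambda_1$, because $H$ is nondecreasing and $\bar\omega/\lambda_1$ is decreasing. At $\lambda_1=\lambda$ it equals $\Gamma d^2$.
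\end{proof}

The upper bound uses the following distortion estimate, which is proved in Appendix A.

\begin{lemma}\label{koebe}
Let $\psi$ be univalent on $\C_{(-2.1\beta,2.1\beta)}$, with $|\psi(\beta)-\psi(-\beta)|=2\beta$. Put $u=|z|/\beta$. The mean of $|\psi'|^2$ over the four points $\pm z,\pm\bar z$ is at most
\[1.434(1+2.9u^2)\ \text{ for }z\in V,\qquad1.434(1+0.62u^2+2.16u^4)\ \text{ for }z\in\bigcup_jD(T_j).\]
\end{lemma}

Put $z_1=(a+1)/2$ and $h=(a-1)/2$, and let
\[M_2=z_1^2+h^2/2,\qquad M_4=z_1^4+3z_1^2h^2+h^4/3 .\]

\begin{lemma}\label{upper}
For $\psi$ as in Lemma \ref{koebe}, we have $\area\psi(\cL)\le\eta$, where
\[\frac\eta{1.434}=K+\sqrt K+0.106+\frac{2.9}{\beta^2}\Big(\frac{\pi K^2}8+\frac\ell2\Big)+2\ell(a-1)^2\Big(1.773+\frac{0.62M_2}{\beta^2}+\frac{2.16M_4}{\beta^4}\Big).\]
\end{lemma}

\begin{proof}
We use \eqref{S} and the coordinate $w=z^2$, in which area has density $1/(2|w|)$.

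In polar coordinates, $\area C$ is half the perimeter of an ellipse with semi-axes $(b^2+\gamma^2)/2$ and $b\gamma$. The perimeter is convex in the minor semi-axis, so
\[\area C\le b^2+\gamma^2+(\pi-2)b\gamma\le K(1-\gamma^2)+(\pi-2)\gamma\sqrt K .\]
A point of $D_\theta((\gamma^2,1))$ has the form $w=\gamma^2+(1-\gamma^2)w'$ with $w'\in D_\theta((0,1))$, and $|w|\ge|w'|$. The integral of $1/(2|w'|)$ over $D_\theta((0,1))$ is $\tan(\theta/2)=\sqrt K$. Hence
\[\area(S\setminus C)\le(1-\gamma^2)^2\sqrt K\le(1-1.6\gamma^2)\sqrt K .\]
Adding these bounds and maximizing over $\gamma$, we get
\[\area S\le K+\sqrt K+\frac{(\pi-2)^2K}{4(K+1.6\sqrt K)}\le K+\sqrt K+0.106 .\]
The integral of $|z|^2$ over $S$ is half the area of the image of $S$ in the $w$-plane. So it is at most $\pi K^2/8+\ell/2$.

The lens $D_\theta(T_1)$ has area $\ell(a-1)^2$. It is star-shaped and symmetric about $z_1$, and it lies in the disk $|z-z_1|<h$. So the means of $|z|^2$ and $|z|^4$ over it are at most $M_2$ and $M_4$.

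By Lemma \ref{geom}(b), $\sum_{j\ge2}|T_j|^2\le0.20445(a-1)^2$. On the corresponding lenses we use $u\le1$, and $3.78\cdot0.20445<0.773$. The lemma now follows from Lemma \ref{koebe}.
\end{proof}

We claim that for a suitable $K$
\begin{equation}\label{num}
\eta\le0.95\cdot4\beta^2\Gamma .
\end{equation}
We split the range of $\beta$ into five intervals. In each of them, Lemma \ref{geom}(a) and (c) at the right endpoint give an upper bound for $a$ and an admissible value of $K$. We then evaluate $\eta$ and $4\beta^2\Gamma$ with these values and with $\beta$ at the left endpoint.
\[
\begin{array}{c|c|c|c|c|c|c}
\beta&a\le&K&\ell\le&\Gamma\ge&\eta\le&4\beta^2\Gamma\ge\\\hline
{[1.845,\,2.05]}&1.808&0.460&0.492&0.423&5.01&5.75\\
{[2.05,\,2.2]}&1.9&0.506&0.520&0.356&5.64&5.98\\
{[2.2,\,2.3]}&1.925&0.533&0.536&0.322&5.73&6.23\\
{[2.3,\,2.4]}&1.925&0.557&0.550&0.295&5.71&6.24\\
{[2.4,\,2.5]}&1.925&0.581&0.564&0.270&5.71&6.22
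\end{array}
\]
This proves \eqref{num}.

We now return to the polynomial $P$. By Proposition \ref{real}, all its renormalizations are tame. Let $D_n=D(\inter I_n)$, and let $f_n$ be the degree two restriction of $P^{q_n}$ onto $D_n$ from Section \ref{Spuzzle}. Let $\mathcal K_n$ be the set of points whose orbits under $f_n$ stay in $D_n$. The postcritical points in $I_n$ lie in its interior. So by Proposition \ref{real}, every $\psi\in\mathcal B_n$ extends univalently to $\C_{\inter(2.1I_n)}$.

\begin{lemma}\label{land}
Let $E$ be $D_n$ or $\mathcal K_n$, and let $k$ be the least time with $P^k(z)\in E$. Then the branch of $P^{-k}$ that sends $P^k(z)$ to $z$ belongs to $\mathcal B_n$.
\end{lemma}

\begin{proof}
Pull $D_n$ back along the orbit. Suppose that the $j$th pullback contains $0$ for some $j\ge1$. Then $P^j(0)\in I_n$, so $q_n$ divides $j$. The $q_n$th pullback contains $P^{j-q_n}(0)\in\inter I_n$, so it is the domain of $f_n$. Thus $P^{k-q_n}(z)\in f_n^{-1}(E)\subset E$, which contradicts the choice of $k$.
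\end{proof}

\begin{proof}[Proof of Theorem \ref{contr}]
Let $\phi\in\mathcal B_{n+1}$ be a branch of $P^{-k}$, and let $x\in\inter I_{n+1}\subset\mathcal K_n$. Let $k_1\le k$ be the first time at which the orbit of $\phi(x)$ is in $\mathcal K_n$. For $0<j<q_n$, the set $P^j(\mathcal K_n)$ lies in a real univalent pullback of $D_n$, which is disjoint from $\inter I_n$. So $q_n$ divides $k-k_1$. By Lemma \ref{land}, we have $\phi=\psi\circ\chi$ with $\psi\in\mathcal B_n$ and $\chi\in\mathcal X$.

Fix $\psi\in\mathcal B_n$ and work in the normalized coordinate of $f_n$. Apply Lemma \ref{lower} to each map $\psi\circ\chi$, and then use Lemmas \ref{disj} and \ref{upper}. We obtain
\[\Gamma\sum_{\chi\in\mathcal X}d_{n+1}(\psi\circ\chi)^2\le\sum_{\chi,U}\area\psi(\chi(E_U))\le\area\psi(\cL)\le\frac\eta{4\beta^2}\,d_n(\psi)^2 .\]
Now use \eqref{num} and sum over $\psi$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{Smain}

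\begin{proof}[Proof of Theorem \ref{main}]
By \cite{Lyu91,Shi}, we may assume that $P=P_c$ is infinitely renormalizable. The orbit of almost every point of $J(P)$ converges to the postcritical set \cite{Lyu83}, \cite[Theorem 3.9]{McM}. This set is minimal and contains $0$. So almost every orbit in $J(P)$ accumulates at $0$.

Suppose first that $P$ has no period doubling. Let $X_n$ be the set of points whose orbits meet $D_n$. By Lemma \ref{land}, $X_n$ is covered by the sets $\psi(D_n)$, $\psi\in\mathcal B_n$. By the Koebe distortion theorem, $\area\psi(D_n)\le C_0\,d_n(\psi)^2$ with an absolute constant $C_0$. The set $\mathcal B_0$ contains only the identity. Thus Theorem \ref{contr} gives
\begin{equation}\label{decay}
\area X_n\le C_0|I_0|^2\,(0.95)^n .
\end{equation}
Almost every point of $J(P)$ lies in every $X_n$, so $J(P)$ has zero area.

In general, choose $n$ beyond the last period doubling. The $n$th renormalization is a quadratic-like map. By the straightening theorem \cite{DH}, it is quasiconformally conjugate to a real quadratic polynomial with no period doubling. So its Julia set has zero area. An orbit that converges to the postcritical set eventually lands in this little Julia set. Hence $J(P)$ has zero area.
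\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Stationary period doubling is Theorem B. In the other cases, $P$ is hybrid equivalent to a real periodic point $f$ of renormalization \cite{Su,McM96}. Let $h$ be the conjugacy from $f$ to $P$, and let $V^n$ be as in Theorem A. By quasisymmetry, $h(V^n)$ has diameter comparable to $|I_n|$. So there is $n_0$ such that $h(V^{n+n_0})\subset D_n$ for all $n$.

By \eqref{decay} and the area distortion theorem for quasiconformal maps \cite{As}, the numbers $\eta_n$ decay exponentially. Theorem A gives $\dim_HJ(f)<2$. This property is preserved by quasiconformal maps \cite{As}.
\end{proof}

\section{Appendix A}

\begin{proof}[Proof of Lemma \ref{koebe}]
Put $L=2.1\beta$. The map $z=2L\zeta/(1+\zeta^2)$ uniformizes $\C_{(-L,L)}$ by the unit disk. Its inverse $\zeta(z)$ is a Pick function with nonnegative Taylor coefficients. Put $r=\zeta(\beta)=2.1-\sqrt{3.41}$, so that $r^2=0.06420\ldots$, and put $\rho=|\zeta(z)|\le ru$.

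Up to an affine map, $\psi$ equals $\varphi(\zeta)=\zeta+\sum_{n\ge2}a_n\zeta^n$, where $|a_n|\le n$ by de Branges' theorem \cite{dB}. Put $x=\operatorname{Re}a_3$. Then
\[\delta=\frac{|\varphi(r)-\varphi(-r)|}{2r}\ge\delta_0+r^2x\ge\delta_1,\qquad\text{where }\ \delta_0=0.97737,\quad\delta_1=\delta_0-3r^2 .\]
The normalization of $\psi$ gives
\[|\psi'(z)|=\frac{|\varphi'(\zeta)|\,|2L\zeta'(z)|}{\delta(1+r^2)},\qquad\frac1{\delta_1^2(1+r^2)^2}\le1.434 .\]
Write $\varphi'=\varphi_e+\varphi_o$ for the decomposition into even and odd parts. The mean of $|\varphi'|^2$ over $\pm\zeta$ is $|\varphi_e|^2+|\varphi_o|^2$.

Let $z\in V$. We bound both parts term by term by those of the Koebe function, which in the variable $z$ is $z/(2(L-z))$. The mean of $|\psi'|^2$ is then at most
\[1.434\cdot\tfrac12\big((1-u/2.1)^{-4}+(1+u/2.1)^{-4}\big).\]
The second factor is convex in $u^2$, and it is at most $1+2.9u^2$ at $u=0$ and at $u=1/1.845$. This proves the first bound.

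Now let $z\in D(T_j)$. Since $\rho\le r$, we have
\[|\varphi_e-1-3a_3\zeta^2|\le28.52\rho^4,\qquad|\varphi_o|\le4\rho+18.61\rho^3 .\]
So the mean of $|\varphi'|^2$ over $\pm\zeta,\pm\bar\zeta$ is at most
\[\alpha+6x\operatorname{Re}\zeta^2,\qquad\text{where }\ \alpha=1+16\rho^2+346\rho^4\ge53\rho^2 .\]
The endpoints of $T_j$ have ratio at most $1.925$, so those of $\zeta(T_j)$ have ratio at most $1.925(1+r^2)$. As $\zeta\in D(\zeta(T_j))$, we get $0.76\rho^2\le\operatorname{Re}\zeta^2\le\rho^2$.

The function $(\alpha+6x\rho^2)/(\delta_0+r^2x)^2$ decreases on $0\le x\le3$, and the function $(\alpha+4.56x\rho^2)/(\delta_0+r^2x)^2$ decreases on $-3\le x\le0$. Both facts follow by differentiation, since $2r^2\alpha\ge6.8\rho^2$. So the worst case is $x=-3$, and the mean of $|\psi'|^2$ is at most
\[1.434\,(1+2.32\rho^2+346\rho^4)\frac{(1+\rho^2)^4}{(1-\rho^2)^2}\le1.434\,(1+0.149u^2+1.4263u^4)(1+0.4647u^2).\]
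For $u\le1$ this is at most $1.434(1+0.62u^2+2.16u^4)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{As} K. Astala. Area distortion of quasiconformal mappings. Acta Math. 173 (1994), 37--60.
\bibitem{AL08} A. Avila and M. Lyubich. Hausdorff dimension and conformal measures of Feigenbaum Julia sets. J. Amer. Math. Soc. 21 (2008), 305--363.
\bibitem{AL22} A. Avila and M. Lyubich. Lebesgue measure of Feigenbaum Julia sets. Ann. of Math. 195 (2022), 1--88.
\bibitem{dB} L. de Branges. A proof of the Bieberbach conjecture. Acta Math. 154 (1985), 137--152.
\bibitem{BH} B. Branner and J. Hubbard. The iteration of cubic polynomials, Part II. Acta Math. 169 (1992), 229--325.
\bibitem{BC} X. Buff and A. Ch\'eritat. Quadratic Julia sets with positive area. Ann. of Math. 176 (2012), 673--746.
\bibitem{DH} A. Douady and J. Hubbard. On the dynamics of polynomial-like mappings. Ann. Sci. \'Ecole Norm. Sup. 18 (1985), 287--343.
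\bibitem{Du} A. Dudko. On Lebesgue measure and Hausdorff dimension of Julia sets of real periodic points of renormalization. Bull. Pol. Acad. Sci. Math. 68 (2020).
\bibitem{DS} A. Dudko and S. Sutherland. On the Lebesgue measure of the Feigenbaum Julia set. Invent. Math. 221 (2020), 167--202.
\bibitem{DL} D. Dudko and M. Lyubich. Local connectivity of the Mandelbrot set at some satellite parameters of bounded type. arXiv:1808.10425.
\bibitem{LS} G. Levin and S. van Strien. Local connectivity of the Julia set of real polynomials. Ann. of Math. 147 (1998), 471--541.
\bibitem{Lyu83} M. Lyubich. Typical behavior of trajectories of the rational mapping of a sphere. Dokl. Akad. Nauk SSSR 268 (1983), 29--32.
\bibitem{Lyu91} M. Lyubich. On the Lebesgue measure of the Julia set of a quadratic polynomial. arXiv:math/9201285.
\bibitem{Lyu97} M. Lyubich. Dynamics of quadratic polynomials, I--II. Acta Math. 178 (1997), 185--297.
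\bibitem{McM} C. McMullen. Complex Dynamics and Renormalization. Princeton Univ. Press, 1994.
\bibitem{McM96} C. McMullen. Renormalization and 3-Manifolds Which Fiber over the Circle. Princeton Univ. Press, 1996.
\bibitem{Mi} J. Milnor. Local connectivity of Julia sets: expository lectures. In: The Mandelbrot Set, Theme and Variations, Cambridge Univ. Press, 2000, 67--116.
\bibitem{QQ} J. Qiao and H. Qu. Area of Julia sets of non-renormalizable cubic polynomials. arXiv:2004.08088.
\bibitem{QQ26} J. Qiao and H. Qu. Arithmetic conditions for Julia sets to have positive area. arXiv:2608.24316.
\bibitem{Sh} W. Shen. Decay of geometry for unimodal maps: an elementary proof. Ann. of Math. 163 (2006), 383--404.
\bibitem{Shi} M. Shishikura. Topological, geometric and complex analytic properties of Julia sets. In: Proceedings of the ICM (Z\"urich, 1994), Birkh\"auser, 1995, 886--895.
\bibitem{Su} D. Sullivan. Bounds, quadratic differentials, and renormalization conjectures. In: AMS Centennial Publications, Vol. II, 1992, 417--466.
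\bibitem{Ya} B. Yarrington. Local connectivity and Lebesgue measure of polynomial Julia sets. Thesis, SUNY Stony Brook, 1995.
\bibitem{Zh} R. Zhang. Zero area of quartic Fibonacci Julia sets. arXiv:2611.18993.
\end{thebibliography}
\end{document}
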